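\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=0.85in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\T{\mathbb{T}}
\newcommand\cE{\mathcal{E}}
\newcommand\cN{\mathcal{N}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}

\title{\scshape\Large The transport exponent of typical quasiperiodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the upper transport exponent of discrete one-dimensional quasiperiodic Schr\"odinger operators with any number of frequencies and a typical Lipschitz, smooth or analytic sampling function. For every rationally independent frequency vector $\alpha$, almost every phase and all moments, it equals $\max(0,1-\min_\sigma\gamma/\beta(\alpha))$, unless the quotient is $0/0$. Here $\gamma$ is the Lyapunov exponent and $\beta(\alpha)$ is the exponential rate of simultaneous rational approximation. No Diophantine condition is imposed, and the typical set of sampling functions does not depend on $\alpha$. For one frequency, lower bounds of the form $1-C\min_\sigma\gamma/\beta(\alpha)$ are due to Jitomirskaya and Zhang and, with $C=3$, to Haeming.
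\end{abstract}

\section*{Introduction}

Let $d\geq1$ and let $f$ be a real Lipschitz function on $\T^d=\R^d/\Z^d$. For $\alpha,\theta\in\T^d$ we consider the operator
\[
(H_{\alpha,\theta}\psi)(x)=\psi(x-1)+\psi(x+1)+V(x)\psi(x),\qquad V(x)=f(\theta+x\alpha),
\]
on $\ell^2(\Z)$. We write $|k|$ for the maximum norm on $\R^d$ and $\|\cdot\|$ for the corresponding distance to $\Z^d$. We call $\alpha$ \emph{irrational} if $1,\alpha_1,\dots,\alpha_d$ are rationally independent. The spectrum $\sigma_\alpha$ is then independent of $\theta$.

The spreading of a particle which starts at the origin is measured by the moments
\[
M_{\alpha,\theta,p}(T)=\frac2T\int_0^\infty e^{-2t/T}\sum_{y\in\Z}|y|^p\,|\langle\delta_y,e^{-itH_{\alpha,\theta}}\delta_0\rangle|^2\,dt,\qquad p>0,
\]
and by the upper and lower transport exponents
\[
\tau^+_{\alpha,\theta}(p)=\limsup_{T\to\infty}\frac{\log M_{\alpha,\theta,p}(T)}{p\log T},\qquad
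\tau^-_{\alpha,\theta}(p)=\liminf_{T\to\infty}\frac{\log M_{\alpha,\theta,p}(T)}{p\log T}.
\]
Both lie in $[0,1]$. The motion is called quasiballistic if $\tau^+=1$.

Two effects compete. Growth of the transfer matrices
\[
\Phi_{[x_1,x_2]}(z)=\begin{pmatrix}z-V(x_2)&-1\\1&0\end{pmatrix}\cdots\begin{pmatrix}z-V(x_1)&-1\\1&0\end{pmatrix}
\]
suppresses transport, while near repetitions of the potential favour it. Their respective strengths are
\[
\gamma(\alpha,z)=\lim_{N\to\infty}\frac1N\int_{\T^d}\log\|\Phi_{[1,N]}(z)\|\,d\theta,\qquad
\beta(\alpha)=\limsup_{q\to\infty}\frac1q\log\frac1{\|q\alpha\|}.
\]
We put $\gamma_0=\gamma_0(\alpha)=\inf_{E\in\sigma_\alpha}\gamma(\alpha,E)$ and $\beta=\beta(\alpha)$.

For $d=1$, Last \cite{La96} found quasiballistic motion for the almost Mathieu operator with $\gamma_0>0$ at certain very Liouville frequencies. Damanik and Tcheremchantsev \cite{DaTc07} showed, for trigonometric polynomials with $\gamma_0>0$, that $\tau^-=0$ always and that $\tau^+=0$ if $\beta=0$. Between these extremes, Jitomirskaya and Zhang \cite{JiZh22} proved $\tau^+\geq1-C\gamma_0/\beta$, and Haeming \cite{Ha24} proved $\tau^+\geq1-3\gamma_0/\beta$ for $\beta>6\gamma_0$, through a bound on the moments that is uniform in $p$. These works leave open the actual dependence of $\tau^+$ on $\beta$.

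We answer this question for typical $f$ and all $d$. Fix $\lambda,\rho>0$ and $0<s\leq1$, and let
\[
\xi(\theta)=\lambda\sum_{k\in\Z^d}e^{-\rho|k|^s}\big(g_k\cos(2\pi k\cdot\theta)+g_k'\sin(2\pi k\cdot\theta)\big),
\]
where $g_k,g_k'$ are independent standard Gaussian variables. Almost surely $\xi$ is a Gevrey function, and it is analytic if $s=1$.

\begin{thm}\label{thm}
Let $f_0:\T^d\to\R$ be Lipschitz. If $d=s=1$, assume that $f_0$ is analytic. Almost surely, $f=f_0+\xi$ has the following properties for every irrational $\alpha\in\T^d$.
\begin{enumerate}[(i)]
\item Unless $\gamma_0(\alpha)=\beta(\alpha)=0$, for almost every $\theta$ and all $p>0$,
\begin{equation}\label{main}
\tau^+_{\alpha,\theta}(p)=\max\Big(0,\;1-\frac{\gamma_0(\alpha)}{\beta(\alpha)}\Big).
\end{equation}
\item Suppose $\gamma_0(\alpha)>0$. For every $\theta$ and all $p>0$ we have $\tau^-_{\alpha,\theta}(p)=0$. Moreover $\tau^+_{\alpha,\theta}(p)=0$ if $\beta(\alpha)=0$, and $\tau^+_{\alpha,\theta}(p)=1$ if and only if $\beta(\alpha)=\infty$.
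\item The restriction of $\gamma$ to irrational frequencies and real energies is jointly continuous.
\end{enumerate}
\end{thm}

The function $f_0$ and the parameters of $\xi$ are at our disposal. Hence the conclusions are typical, in the sense of prevalence \cite{HSY92}, among Lipschitz, $C^r$, $C^\infty$ and Gevrey functions, and among functions analytic in a given strip. The proof gives \eqref{main} for the moments without time averaging as well. For $d\geq2$, only \emph{simultaneous} approximation enters the formula: the small divisors $\|k\cdot\alpha\|$ may decay arbitrarily fast.

The inequality $\geq$ in \eqref{main} holds for every Lipschitz $f$ and every phase (Lemma \ref{lower}). The opposite inequality is the main point, and it is false without some restriction on $f$. Indeed, if $f(\theta)=f_1(2\theta)$, then Lemma \ref{lower} applies with the frequency $2\alpha$, and $\beta(2\alpha)$ can equal $2\beta(\alpha)$. We make no claim about the case $\gamma_0=\beta=0$.

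Subpolynomial or logarithmic upper bounds at all times are known under various arithmetic conditions which imply $\beta=0$; see \cite{DaTc07,JiMa17,HaJi19,ShSo23,BJLWWY25}, and \cite{LiWa26} for the sharpness of the logarithmic scale. In the singular continuous regime $0<\gamma_0<\beta<\infty$, the closest result known to us is that of Jitomirskaya, Liu and Tcheremchantsev \cite{JLT25}. They bound the packing dimension of the spectral measures of the almost Mathieu operator by $2(1-\gamma_0/\beta)$. An upper bound on a spectral dimension does not, however, bound the transport. Part (iii) shows that the continuity assumed in \cite{Ha24} is typical. It holds for all analytic $f$ \cite{BoJi02,Bo05}, but can fail for Gevrey $f$ \cite{XuZh26}; see also \cite{WaYo13}.

The picture behind \eqref{main} is that of Bloch oscillations. If $h=\|q\alpha\|\approx e^{-\beta q}$, the operator is locally $q$-periodic, with bands of width about $e^{-\gamma q}$, as in \cite{La96,Ha24}. From one period to the next the bands are displaced by about $h$. The particle should therefore move with speed $e^{-\gamma q}$ up to time $1/h$, and then turn back. To justify this we must show that \emph{all} bands are as narrow as the Lyapunov exponent predicts, and that they really are displaced. The first point is delicate, since the orbit may stay close to a subtorus for a very long time, so that averages over $\theta$ give no information about it. We deal with this in Proposition \ref{growth}, by an induction on the distance from the spectral parameter to the real axis.

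Variations of the sampling function were used to exclude resonances by Chan \cite{Ch08}, Chulaevsky \cite{Ch12} and Chulaevsky and Sodin \cite{ChSo19}, at large coupling and under arithmetic restrictions. Our Lemma \ref{few} adapts the idea of the Wegner estimate in \cite{ChSo19}. The passage from resolvents to upper bounds on the dynamics follows \cite{DaTc07,DaTc08}. The lower bound combines the sharp form \cite{AYZ17} of Gordon's argument \cite{Go76} with an approximate version of the identity of Damanik, Killip and Simon \cite{DKS10} for the discriminant of a periodic operator.

\section{Time evolution and finite-volume determinants}\label{sec1}

This section is deterministic, and $f$ is any Lipschitz function. We write $H=H_{\alpha,\theta}$. For an interval $J\subset\Z$, let $H_J$ be the restriction of $H$ to $J$ and let $G_J=(H_J-z)^{-1}$, $G=G_\Z$. For finite $J$ put
\[
u_J(z)=\log|\det(H_J-z)|,\qquad z=E+i\delta,\quad 0<\delta\leq\tfrac12 .
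\]
This function is harmonic in $z$ and increasing in $\delta$. By Cramer's rule, $e^{-u_J}=|G_J(x_1,x_2)|$ for $J=[x_1,x_2]$, so
\begin{equation}\label{trivial}
u_J(E+i\delta)\geq\log\delta .
\end{equation}
Adding or cutting one bond is a Hermitian perturbation of rank two and norm one. Hence
\begin{equation}\label{bond}
\text{it changes $\log|\det(\,\cdot\,-z)|$ by at most $2\log(1+1/\delta)\leq4\log(1/\delta)$.}
\end{equation}
If $J$ lies strictly between two sites $x,y$ of a finite or infinite interval $I$, cutting the two bonds at the ends of $J$, one after the other, gives
\begin{equation}\label{cross}
|G_I(x,y)|\leq\delta^{-2}e^{-u_J(z)}.
\end{equation}
Finally, $u_J+\log(2/\delta)$ is positive on $\{\Im z>\delta/2\}$. Harnack's inequality in this half-plane gives
\begin{equation}\label{harnack}
u_J(E+i\delta)\geq\frac{\delta}{2\delta_0}\,u_J(E+i\delta_0)-\log\frac2\delta,\qquad\delta\leq\delta_0 .
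\end{equation}

We shall use three standard facts. The first is the ballistic bound $|\langle\delta_y,e^{-itH}\delta_0\rangle|\leq Ce^{t-c|y|}$. The second is the Thouless formula, which identifies $\gamma(\alpha,\cdot)$ with the logarithmic potential of the density of states. The third follows from Furman's theorem \cite{Fu97} and submultiplicativity: if $\alpha_*$ is irrational, $z_*\in\C$ and $\eps>0$, then
\begin{equation}\label{furman}
\|\Phi_J(z)\|\leq Ce^{(\gamma(\alpha_*,z_*)+\eps)|J|}
\end{equation}
for all $\theta$, all $J$, and all $(\alpha,z)$ in a neighbourhood of $(\alpha_*,z_*)$.

Let $\cE=[-\|f\|_\infty-3,\|f\|_\infty+3]$ and fix $p>0$. We say that $R\geq1$ \emph{confines at time $T$} if, for every $E\in\cE$, each of $[1,R]$ and $[-R,-1]$ contains an interval $J$ with
\[
u_J(E+i/T)\geq(p+3)\log T .
\]

\begin{lemma}\label{confine}
The following holds for large $T$.
\begin{enumerate}[(i)]
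\item If $R$ confines at time $T$, then $\sum_y|y|^p|\langle\delta_y,e^{-itH}\delta_0\rangle|^2\leq CR^p$ for $0\leq t\leq T$.
\item Let $\delta_0\leq1/e$ and $n=\lceil\max(1,T\delta_0)\log^2T\rceil$. Suppose that $u_J(E+i\delta_0)\geq5\log(1/\delta_0)$ for all $E\in\cE$ and all $J=\pm(j\ell+[1,\ell])$, $0\leq j<n$. Then $n\ell$ confines at time $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $e^{-itH}$ as a Cauchy integral over the rectangle with horizontal sides $\cE\pm i/T$. On these sides $|G(0,y)|\leq T^{-p-1}$ for $|y|>R$, by \eqref{cross}. On the vertical sides $|G(0,y)|\leq Ce^{-c|y|}$, by the Combes--Thomas estimate. Thus the sites $R<|y|\leq T^2$ contribute at most $C$. So do the sites $|y|>T^2$, by the ballistic bound.

(ii) By \eqref{bond}, $u_J(E+i\delta_0)\geq n$ for $J=\pm[1,n\ell]$. Use monotonicity if $\delta_0\leq1/T$, and \eqref{harnack} otherwise. In both cases $u_J(E+i/T)\geq\frac12\log^2T-\log2T$.
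\end{proof}

\begin{lemma}\label{lower}
Let $\alpha$ be irrational with $\beta>\gamma_0$, and let $0<a<1-\gamma_0/\beta$. There are $c>0$ and $T_k\to\infty$ such that $M_{\alpha,\theta,p}(T_k)\geq cT_k^{ap}$ for all $\theta\in\T^d$ and $p>0$.
\end{lemma}

\begin{proof}
Choose $E_0\in\sigma_\alpha$ and $\gamma(\alpha,E_0)<\gamma'<b<\beta$ with $a<1-\gamma'/b$. Let $q\to\infty$ along integers with $\|q\alpha\|\leq e^{-bq}$, and set
\[
T=e^{bq},\qquad\eps=e^{(\gamma'-b)q},\qquad D_y(z)=\tr\Phi_{[y,y+q-1]}(z).
\]
All estimates below are uniform in $\theta$.

\emph{A recursion with step $q$.} Suppose that $H\psi=z\psi$ on $[y-q,y+q-1]$, and let $\Psi(x)=(\psi(x),\psi(x-1))^{\mathsf T}$. Variation of constants for the sequence $\Psi(\cdot-q)$ gives
\[
\Phi_{[y,y+q-1]}^{-1}\Psi(y)=\Psi(y-q)+\sum_{x=y}^{y+q-1}\big(V(x)-V(x-q)\big)\psi(x-q)\,\Phi_{[y,x]}^{-1}\binom10 .
\]
Add $\Phi_{[y,y+q-1]}\Psi(y)=\Psi(y+q)$ and use $\Phi+\Phi^{-1}=(\tr\Phi)I$. The first component reads
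\begin{equation}\label{rec}
\psi(y+q)+\psi(y-q)=D_y(z)\psi(y)+\sum_{x=y-q}^{y-1}c_{y,x}(z)\psi(x),
\end{equation}
where the $c_{y,x}$ are polynomials independent of $\psi$. By cyclicity of the trace, $|D_{y+1}-D_y|\leq|V(y+q)-V(y)|\,\|\Phi_{[y+1,y+q-1]}\|$. So \eqref{furman} and Cauchy's estimate yield a disc $O$ centred at $E_0$ on which, for large $q$,
\begin{equation}\label{small}
|c_{y,x}|,\quad|D_{y+1}-D_y|,\quad T^{-1}|D_y'|\ \leq\ \eps q^{-3}.
\end{equation}

\emph{The spectral weight inside the bands.} Let $\mu$ be the spectral measure of $\delta_0$. Its support contains $E_0$. Otherwise $-1/G(0,0)=z-V(0)+m_+(z)+m_-(z)$ would be meromorphic near $E_0$ and real on the real axis, where $m_\pm$ are the half-line Weyl functions. Both half-line operators would then have discrete spectrum near $E_0$, whereas $\sigma_\alpha$ is the essential spectrum of $H$.

Fix a continuous $\chi:\R\to[0,1]$ with compact support in $O$ and $\chi(E_0)=1$. Then $\|\chi(H_{\alpha,\theta})\delta_0\|$ is a positive continuous function of $\theta$. Every finitely supported vector has the form $P_0(H)\delta_0+P_1(H)\delta_1$ with polynomials $P_0,P_1$, so it vanishes if it is annihilated by all formal solutions at all energies. Therefore \eqref{rec} implies
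\[
\delta_q+\delta_{-q}=D_0(H)\delta_0+\sum_{x=-q}^{-1}c_{0,x}(H)\delta_x .
\]
Apply $\chi(H)$. We have $\|\chi(H)\delta_{\pm q}\|=\|\chi(H)\delta_0\|+o(1)$ because $\|q\alpha\|\to0$, and $\langle\delta_q,\chi^2(H)\delta_{-q}\rangle\to0$ by polynomial approximation. Hence $\int D_0^2\chi^2\,d\mu=(2+o(1))\int\chi^2\,d\mu$. By Chebyshev's inequality, the set $S=\{E\in\operatorname{supp}\chi:|D_0(E)|\leq\sqrt3\}$ satisfies $\mu(S)\geq c$.

\emph{Spreading of the resolvent.} Let $S'$ be the $1/T$-neighbourhood of $S$, let $E\in S'$, $z=E+i/T$, and $\psi=G(\cdot,0)$. By \eqref{small},
\[
|\Re D_y(z)|\leq1.8,\qquad|\Im D_y(z)|\leq\eps q^{-3}\qquad(|y|\leq2/\eps).
\]
Fix a sign, and put $U_j=(\psi(\pm(jq+x)))_{x=1}^q\in\C^q$ and $d_j=\Re D_{\pm jq}(z)$. For $1\leq j\leq1/(\eps q)$, \eqref{rec} and \eqref{small} give $|d_{j+1}-d_j|\leq\eps/q$ and, in the Euclidean norm,
\[
\|U_{j+1}+U_{j-1}-d_jU_j\|\leq\frac\eps q\big(\|U_{j-1}\|+\|U_j\|+\|U_{j+1}\|\big).
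\]
The form $Q_j=\|U_j\|^2+\|U_{j-1}\|^2-d_j\Re\langle U_j,U_{j-1}\rangle$ is comparable to $\|U_j\|^2+\|U_{j-1}\|^2$, and it is conserved by the exact recursion with constant $d_j$. Thus $Q_{j+1}=(1+O(\eps/q))Q_j$, and all $Q_j$ in this range are comparable. Since $T^a\leq1/(4\eps)$ and $|\psi(0)|\leq C(|\psi(1)|+|\psi(2)|)$, we obtain
\[
\sum_{|y|>T^a}|\psi(y)|^2\geq c\sum_y|\psi(y)|^2=cT\,\Im G(0,0).
\]
By Plancherel's theorem,
\[
M_{\alpha,\theta,p}(T)=\frac1{\pi T}\int_\R\sum_y|y|^p|G(y,0)|^2\,dE\geq\frac{cT^{ap}}\pi\int_{S'}\Im G(0,0)\,dE\geq\frac c2\,\mu(S)\,T^{ap}.\qedhere
\]
\end{proof}

\section{Proof of the theorem}\label{sec2}

We call $q\geq1$ a \emph{denominator} of $\alpha\in\T^d$ if $\|q\alpha\|<\|j\alpha\|$ for $1\leq j<q$. For any $q$, let $\alpha_q$ be a point of $q^{-1}\Z^d$ nearest to $\alpha$, so that $\|\alpha-\alpha_q\|=\|q\alpha\|/q$. If $q$ is a denominator of $\alpha$, then $\alpha_q$ has order exactly $q$ in $\T^d$, and so $q$ is also a denominator of $\alpha_q$. Consecutive denominators $q<q'$ satisfy
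\begin{equation}\label{denom}
\frac1{2q'}\leq\|q\alpha\|\leq(q')^{-1/d}.
\end{equation}
The first inequality holds because $\|\alpha_q-\alpha_{q'}\|\geq1/(qq')$. The second holds because the $q'$ points $0,\alpha,\dots,(q'-1)\alpha$ are $\|q\alpha\|$-separated.

From now on $f=f_0+\xi$ is as in the theorem. We need two propositions. The first says that the Lyapunov exponent is visible on \emph{every} interval whose length is a denominator, at an exponentially small distance from the real axis.

\begin{prop}\label{growth}
Almost surely the following holds. For every irrational $\alpha_*$, every $E_*\in\R$ and every $\eps>0$, there are $\eta>0$, $q_0$ and a neighbourhood $U$ of $(\alpha_*,E_*)$ in $\T^d\times\R$ such that
\[
u_J(E+ie^{-\eta q})\geq(\gamma(\alpha_*,E_*)-\eps)\,q
\]
whenever $(\alpha,E)\in U$, $\theta\in\T^d$, and $q=|J|\geq q_0$ is a denominator of $\alpha$.
\end{prop}

The second concerns the $q\times q$ matrix $A_q(\theta)$ by which $H_{\alpha_q,\theta}$ acts on $q$-periodic sequences.

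\begin{prop}\label{periodic}
Almost surely the following holds. Let $\alpha$ be irrational with $\gamma_0(\alpha)>0$, let $0<\eps<\frac12$ be rational, and let $q$ be a sufficiently large denominator of $\alpha$. For each $w\in\T^d$ with $e^{-q/\eps}\leq\|w\|\leq e^{-3\eps q}$, all $\theta$ outside a set of measure $q^{-2}$ satisfy:
\begin{enumerate}[(a)]
\item the $q$ eigenvalues of $A_q(\theta)$ are at distance at least $e^{-\eps q}$ from each other;
\item $\dist\big(\sigma(A_q(\theta)),\sigma(A_q(\theta+w))\big)\geq e^{-\eps q}\|w\|$.
\end{enumerate}
\end{prop}

For $s<d$ these are proved in Sections \ref{sec3} and \ref{sec4}. The remaining case $d=s=1$ is treated in Section \ref{sec5}.

\begin{proof}[Proof of Theorem \ref{thm}]
\emph{Part (iii).} Upper semicontinuity follows from \eqref{furman}. Let $(\alpha,E)\in U$ be as in Proposition \ref{growth}, with $\alpha$ irrational. Since $e^{u_J}$ is the modulus of an entry of $\Phi_J$, the proposition and \eqref{furman} at $(\alpha,E)$ give $\gamma(\alpha,E)\geq\gamma(\alpha_*,E_*)-\eps$. This proves continuity. By the Thouless formula, $\gamma(\alpha,\cdot)$ is concave on each component of $\R\setminus\sigma_\alpha$ and tends to infinity at $\pm\infty$. Hence $\gamma(\alpha,E)\geq\gamma_0$ for all real $E$.

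Lemma \ref{lower} gives all the lower bounds in (i) and (ii). Together with $\tau^+\leq1$, it proves \eqref{main} if $\gamma_0=0<\beta$ or $\beta=\infty$. We now fix $\alpha$ with $\gamma_0>0$.

\emph{Part (ii).} By Proposition \ref{growth} and compactness of $\cE$, for each $\kappa>0$ there is $\eta(\kappa)>0$ such that
\begin{equation}\label{unif}
u_J(E+ie^{-\eta(\kappa)q})\geq(\gamma_0-\kappa)q,\qquad|J|=q,\quad E\in\cE,\quad\theta\in\T^d,
\end{equation}
for all large denominators $q$ of $\alpha$, at both frequencies $\alpha$ and $\alpha_q$. Fix $p$ and put
\[
\eta_0=\min(\eta(\gamma_0/2),\gamma_0/10),\qquad K=\max(1/\eta_0,\,2(p+3)/\gamma_0).
\]
By \eqref{unif}, every large denominator $q'\geq K\log T$ confines at time $T$. For $T=e^{q'/K}$, Lemma \ref{confine}(i) and the ballistic bound give $M_{\alpha,\theta,p}(\sqrt T)\leq C\log^pT$. Thus $\tau^-=0$.

Suppose now that $\beta<b<\infty$ and $0<a<1$. By Lemma \ref{confine}(i), to prove $\tau^+\leq a$ it suffices to show that $T^a$ confines at every large time $T$. Let $q<K\log T\leq q'$ be consecutive denominators and let $h=\|q\alpha\|$. If $q'\leq T^a$ we are done. Otherwise \eqref{denom} gives
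\begin{equation}\label{regime}
e^{-bq}\leq h\leq T^{-a/d}\leq e^{-aq/(dK)} .
\end{equation}
In particular $q$ is comparable to $\log T$. Apply Lemma \ref{confine}(ii) with $\ell=q$ and $\delta_0=e^{-\eta_0q}\leq T^{-a\eta_0/(bd)}$. It shows that $T^a$ confines as soon as $a>1-a\eta_0/(bd)$. Letting $b\downarrow\beta$, we find that for every $\theta$
\[
\tau^+_{\alpha,\theta}(p)\leq\frac{d\beta}{d\beta+\eta_0}.
\]
This completes (ii), and proves (i) when $\beta=0$.

\emph{Part (i) for $0<\beta<\infty$.} Fix $a$ with $\max(0,1-\gamma_0/\beta)<a<1$, and then $b>\beta$ with $a_0:=\max(0,1-\gamma_0/b)<a$. We show that, for almost every $\theta$, $T^a$ confines at all large times $T$. This suffices, because only rational $a$ and integer $p$ need be considered. As before we may assume \eqref{regime}.

Let $\kappa>0$ be small in terms of $a,a_0,d,K,\gamma_0$, and let $0<\eps\leq\min(\kappa,\eta(\kappa)/2)$ be rational. Define
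\[
\delta_0=\max\big(e^{-(\gamma_0-12\kappa)q},\,q^3h\big),\qquad j_q=\lceil e^{2\eps q}\delta_0/h\rceil,\qquad w=j_q\,q\alpha .
\]
These depend on $q$ but not on $T$. By \eqref{regime} and the smallness of $\kappa$, we have $\|w\|=j_qh\in[e^{-q/\eps},e^{-3\eps q}]$. By Proposition \ref{periodic} and the Borel--Cantelli lemma, almost every $\theta$ satisfies (a), and (b) for both $w$ and $-w$, for all large $q$ under consideration. Fix such a $\theta$.

\begin{claim}\label{barrier}
Let $\|\theta'-\theta\|\leq e^{-2\eps q}$, $E\in\cE$, and $z\in\{E+i/T,\,E+i\delta_0\}$. If $\dist(z,\sigma(A_q(\theta')))\geq\delta_0$, then the operator $H_{\alpha,\theta'}$ satisfies $u_J(z)\geq\kappa q^2$ for $J=\pm[1,q^2]$.
\end{claim}

\emph{Proof.} Let $D$ be the trace of the transfer matrix of $H_{\alpha_q,\theta'}$ over one period, so that $D(z)-2=\det(z-A_q(\theta'))$. By \eqref{unif} and \eqref{bond},
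\[
\log|D(E'+ie^{-2\eps q})-2|\geq(\gamma_0-9\kappa)q,\qquad E'\in\cE .
\]
The eigenvalues of $A_q(\theta')$ are at least $\frac12e^{-\eps q}$ apart. So all of them, except the one nearest to $E'$, are at distance at least $\frac14e^{-\eps q}$ from $E'$. Comparing the products over eigenvalues factor by factor, we get
\begin{equation}\label{disc}
|D(z')-2|\geq e^{(\gamma_0-10\kappa)q}\dist\big(z',\sigma(A_q(\theta'))\big)\qquad\text{whenever }\Re z'\in\cE .
\end{equation}
The spectrum of $H_{\alpha_q,\theta'}$ is the set of real energies where $|D|\leq2$. By \eqref{disc} it lies within $\delta_0/2$ of $\sigma(A_q(\theta'))$, and hence at distance at least $\delta_0/2$ from $z$. Also $|D(z)-2|\geq e^{2\kappa q}$.

Let $B$ be the matrix of $H_{\alpha_q,\theta'}$ on $q^2$-periodic sequences, indexed by $J$. Then $\det(z-B)=v^q+v^{-q}-2$, where $v+1/v=D(z)$. So $\log|\det(z-B)|\geq\frac32\kappa q^2$. Replacing $\alpha_q$ by $\alpha$ on the diagonal moves each of the $q^2$ eigenvalues by at most $Cqh\leq C\delta_0q^{-2}$, which changes this logarithm by at most $C$. Cutting the periodic bond costs at most $Cq$, by \eqref{bond}. This proves the claim.

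\smallskip
We use the claim twice. First, by (b), $\sigma(A_q(\theta))$ is at distance at least $2\delta_0$ from $\sigma(A_q(\theta\pm w))$. So for each $z=E+i/T$ the claim applies either to $\theta'=\theta$ or to both phases $\theta'=\theta\pm w$. Since $\theta\pm w$ corresponds to a shift by $\pm j_qq$ sites, $j_qq+q^2$ confines at time $T$.

Second, let $n$ be as in Lemma \ref{confine}(ii), and suppose that $nq\leq j_q$. The phases $\theta\pm jq^2\alpha$, $0\leq j<n$, are then within $\|w\|$ of $\theta$, and the claim applies to all of them with $z=E+i\delta_0$. By Lemma \ref{confine}(ii), $nq^2$ confines at time $T$.

In all cases $2q^3\min(n,j_q)$ confines. Let $X=\min(T,1/h)$. By \eqref{regime}, $e^{-\gamma_0q}\leq h^{\gamma_0/b}\leq X^{-\gamma_0/b}$. Therefore
\[
2q^3\min(n,j_q)\leq e^{3\eps q}\max(1,\delta_0X)\leq e^{15\kappa q}\max(1,X^{1-\gamma_0/b})\leq T^{a_0+15\kappa K}\leq T^a.\qedhere
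\]
\end{proof}

\section{Proof of Proposition \ref{growth}}\label{sec3}

For a real trigonometric polynomial $\phi$, with degree measured in the maximum norm, put
\begin{equation}\label{norm}
\|\phi\|_*=\lambda^{-1}\Big(\sum_ke^{2\rho|k|^s}|\hat\phi(k)|^2\Big)^{1/2}\leq\lambda^{-1}e^{\rho(\deg\phi)^s}\|\phi\|_\infty .
\end{equation}
This norm is translation invariant. Randomness enters only through the following fact. If finitely many $\phi_i$ satisfy $\sum\|\phi_i\|_*^2\leq1$, then
\begin{equation}\label{split}
\xi\ \text{ has the law of }\ \xi'+\sum_i\zeta_i\phi_i,
\end{equation}
where the $\zeta_i$ are standard Gaussians, independent of each other and of the random function $\xi'$. Indeed, in the coordinates $(g_k,g_k')$ the polynomial $\phi_i$ is represented by a vector $v_i$ of length $\|\phi_i\|_*$, and $I-\sum v_iv_i^{\mathsf T}\geq0$ is a covariance.

In the rest of this section and in the next one we assume $s<d$. We fix $E$ and abbreviate $u_I(n)=u_I(E+ie^{-n})$. If $E_j$ are the eigenvalues of $H_I$, then
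\[
\cN_I(n):=-\frac{d}{dn}u_I(n)=\sum_j\frac{e^{-2n}}{(E_j-E)^2+e^{-2n}}=e^{-n}\sum_{x\in I}\Im G_I(x,x)
\]
is a smoothed count of the eigenvalues near $E$. It decreases in $n$, so for integers $n_0\leq n_1$
\begin{equation}\label{loss}
u_I(n_1)\geq u_I(n_0)-\sum_{n_0\leq n<n_1}\cN_I(n).
\end{equation}
In particular \eqref{trivial} gives
\begin{equation}\label{logholder}
\cN_I(n)\leq\frac{u_I(0)-u_I(n)}n\leq C\Big(1+\frac{|I|}n\Big).
\end{equation}
Our task is to improve this to a bound that is summable in $n$. We shall also use that cutting a bond changes the eigenvalue counting function by at most $1$, and hence changes $\cN_I(n)$ by at most $2$.

Let $m=12d+8$. An interval $\Lambda$ is \emph{resonant} at scale $n$ if $\dist(E,\sigma(H_\Lambda))\leq e^{-n/2}$. A triple $(\ell,t,F)$ of positive integers with $\ell\leq n^2$ and $F\leq n$ is \emph{separating} for $(\alpha,n)$ if, for any distinct $j_1,\dots,j_m\in[0,F)$, there are real trigonometric polynomials $\phi_1,\dots,\phi_m$ with
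\begin{equation}\label{sep}
\|\phi_i\|_*\leq e^{n/8},\qquad|\phi_i(j_{i'}t\alpha+x\alpha)-\delta_{ii'}|\leq\frac1{2m}\quad(1\leq i'\leq m,\ 1\leq x\leq\ell).
\end{equation}

\begin{lemma}\label{few}
Almost surely, for all large $n$, all $\alpha,\theta\in\T^d$, all $|E|\leq n$ and every separating triple, fewer than $m$ of the intervals $jt+[1,\ell]$, $0\leq j<F$, are resonant.
\end{lemma}

\begin{proof}
Fix $\ell$ and $j_1,\dots,j_m$, in one of at most $n^{m+2}$ ways. Treat $w=t\alpha$ as an independent parameter. In the deterministic set of those $(\alpha,w,\theta,E)$ for which \eqref{sep} can be satisfied, choose a maximal $e^{-n}$-separated subset. It has at most $Cne^{(3d+1)n}$ points.

Fix one of these points. By \eqref{split} we may write $\xi=\xi'+\sum\zeta_i\phi_i(\cdot-\theta)$, where now $\zeta_i$ has variance $e^{-n/4}/m$. Condition on $\xi'$, select an eigenvalue of each of the $m$ intervals by its index, and call these $E_1(\zeta),\dots,E_m(\zeta)$. By \eqref{sep} and the min-max principle,
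\[
|E_i(\zeta)-E_i(\zeta')-(\zeta_i-\zeta_i')|\leq\tfrac12|\zeta-\zeta'|.
\]
So the set of $\zeta$ with $|E_i(\zeta)-E|\leq2e^{-n/2}$ for all $i$ has diameter at most $8e^{-n/2}$. The probability that all $m$ intervals have an eigenvalue within $2e^{-n/2}$ of $E$ is therefore at most
\[
(C\ell e^{-3n/8})^m\leq e^{-mn/4}=e^{-(3d+2)n}.
\]
By the Borel--Cantelli lemma, for large $n$ this happens at none of the chosen points. Moving the parameters by $e^{-n}$ changes the potential and the energy by at most $C(f)n^2e^{-n}$, and the lemma follows.
\end{proof}

We fix $f$ for which Lemma \ref{few} holds. The rest of the section is deterministic. We let $E$ range over a fixed bounded set, we take $n$ large, and $I$ denotes an interval of length $N$.

\begin{lemma}\label{count}
If $(\ell,t,F)$ is separating, $n\leq\ell\leq N$ and $Ft\leq N$, then
\[
\cN_I(n)\leq C\Big(\frac N{nF}+\frac\ell n+\frac N\ell\Big).
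\]
The term $N/\ell$ may be omitted if $5$ divides $\ell$ and $u_J(n)\geq4n$ for all intervals $J$ of length $\ell/5$.
\end{lemma}

\begin{proof}
Any $Ft$ consecutive integers split into $t$ progressions of length $F$ and step $t$. By Lemma \ref{few}, at most $m(N/F+t)\leq2mN/F$ of the intervals $\Lambda\subset I$ of length $\ell$ are resonant. For these we use \eqref{logholder}, and for the others $\cN_\Lambda(n)\leq\ell e^{-n}$. Hence
\begin{equation}\label{average}
\frac1\ell\sum_{\Lambda\subset I,\ |\Lambda|=\ell}\cN_\Lambda(n)\leq\frac{CN}{nF}.
\end{equation}
Cut $I$ into intervals of length $\ell$ and at most two shorter ones. The cuts cost $CN/\ell$ and the shorter intervals contribute $C\ell/n$. Averaging over the $\ell$ positions of the cuts proves the first assertion.

For the second, call $x$ \emph{deep} in an interval $\Lambda\subset I$ if $x\in\Lambda$ and $x$ is at distance more than $\ell/5$ from each endpoint of $\Lambda$ that is not an endpoint of $I$. The resolvent identity and \eqref{cross} then give
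\[
e^{-n}|G_I(x,x)-G_\Lambda(x,x)|\leq2e^{-2n}.
\]
A site at distance at least $\ell$ from the ends of $I$ is deep in at least $\ell/2$ of the intervals in \eqref{average}. So these sites contribute at most $CN/(nF)$ to $\cN_I(n)$. Each remaining site is deep in the initial or the final interval of $I$ of length $\min(2\ell,N)$. By \eqref{logholder}, these sites contribute at most $C\ell/n$.
\end{proof}

We have two sources of separating triples. The first is a character which varies slowly along the orbit. Put
\[
c_0=\frac1{m+4},\qquad L_n=\frac1m\Big(\frac n{16\rho}\Big)^{1/s}.
\]

\begin{lemma}\label{slow}
Let $n\leq N$. Suppose that $k\in\Z^d$ satisfies $|k|\leq L_n$ and $\omega:=\|k\cdot\alpha\|\geq e^{-\sqrt n}/N$. Then
\[
\cN_I(n)\leq C\,\frac Nn\Big(\frac1n+\frac nN+n\omega\Big)^{c_0}.
\]
\end{lemma}

\begin{proof}
Let $F=\lfloor\min(n,N/n,1/(n\omega))^{c_0}\rfloor$. By \eqref{logholder} we may assume that $F$ exceeds a large constant. Put
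\[
\ell=nF,\qquad t=\Big\lfloor\frac{\min(N,1/\omega)}{2F}\Big\rfloor\geq\frac{\ell F^{m+2}}4 .
\]
The points $v_j=e^{2\pi ijt\,k\cdot\alpha}$, $0\leq j<F$, have mutual distances between $4t\omega$ and $2\pi Ft\omega$. For $y=(jt+x)\alpha$ with $1\leq x\leq\ell$ we have $|e^{2\pi ik\cdot y}-v_j|\leq2\pi\ell\omega$. Thus the polynomials
\[
\phi_i(y)=\Re\prod_{i'\neq i}\frac{e^{2\pi ik\cdot y}-v_{j_{i'}}}{v_{j_i}-v_{j_{i'}}}
\]
take the values required in \eqref{sep} up to an error $CF^{m-2}\ell/t\leq CF^{-4}$. Their degree is at most $mL_n$, and $t\omega\geq e^{-\sqrt n}/(4n)$. So $\|\phi_i\|_*\leq e^{n/16+o(n)}$ by \eqref{norm}. The triple is separating, and Lemma \ref{count} gives $\cN_I(n)\leq CN/(nF)$.
\end{proof}

The second source is interpolation on orbit segments which do not return too closely. Let $\nu=2/c_0$. We call an integer $\ell$ \emph{admissible} for $\alpha$ if
\[
\|j\alpha\|\geq\frac{j^{-\nu}}{2\ell}\qquad(1\leq j<\ell).
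\]
By \eqref{denom}, denominators are admissible.

\begin{lemma}\label{interp}
Let $\alpha_*$ be irrational and $B,\eps>0$. The following holds for $\alpha$ close enough to $\alpha_*$ and $\ell\geq\ell_0$ admissible for $\alpha$. Let $X$ be a union of at most $m$ translates of $\{\alpha,\dots,\ell\alpha\}$ at mutual distance at least $\ell^{-B}$. For every $Y\subset X$ there is a real trigonometric polynomial $\phi$ with $\|\phi\|_*\leq e^{\eps\ell}$ and $|\phi-1_Y|\leq1/(2m)$ on $X$.
\end{lemma}

\begin{proof}
We first show that a ball of radius $r$ contains at most $1+C\ell r^{1/(\nu+2)}$ points of one translate. If it contains two, let $q<\ell$ be the least positive integer with $h=\|q\alpha\|\leq2r$. The number of points is at most $1+\ell/q$. On the other hand, the translate splits into $q$ progressions with at most $2\ell/q$ points each, which advance by $h$ in some coordinate. Each progression passes through the corresponding side of the ball at most $2\ell h/q+2$ times, with at most $4r/h$ points per passage. So the number is also at most $8r(\ell+q/h)\leq24r\ell q^{\nu+1}$. The smaller of the two bounds is as claimed.

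Now fix a small $r>0$. We assert that, for all $x\in X$,
\begin{equation}\label{energy}
\sum_{x'\in X,\ 0<\|x'-x\|\leq r}\log\frac d{\|x'-x\|^2}\leq\Sigma:=C_1r^d\log(1/r)\,\ell,
\end{equation}
where $C_1=C_1(d)$. Distinct points of $X$ are at distance at least $\ell^{-C}$. By the counting bound, the terms with $\|x'-x\|<r_1$ contribute at most $C\log\ell+C\ell r_1^{1/(\nu+2)}\log(1/r_1)$. This is less than $r^d\ell$ if $r_1$ is small and $\ell$ is large. The other terms are dominated by $m$ Birkhoff sums of a fixed continuous function with integral $O(r^d\log(1/r))$. By unique ergodicity, its averages of some fixed length are uniformly $O(r^d\log(1/r))$ at the frequency $\alpha_*$. The same then holds at all nearby frequencies, and so for all long averages. This proves \eqref{energy}.

Let $\mathsf T_D$ be the Chebyshev polynomial of degree $D=\lceil2\Sigma/r\rceil$, and put
\[
P(y)=\prod_{i=1}^d\frac{\mathsf T_D(\cos2\pi y_i+1-\cos2\pi r)}{\mathsf T_D(2-\cos2\pi r)},\qquad\varrho(y)=\frac1d\sum_{i=1}^d\sin^2\pi y_i .
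\]
Each denominator is at least $\frac12(1+2\sin\pi r)^D\geq\frac12e^{rD}$. Hence $P(0)=1$, $|P|\leq1$, and $|P(y)|\leq2e^{-2\Sigma}$ for $\|y\|\geq r$. Also $\|y\|^2/d\leq\varrho(y)\leq1$. By \eqref{energy}, the polynomial
\[
\phi_x(y)=P(y-x)\prod_{x'\in X,\ 0<\|x'-x\|\leq r}\frac{\varrho(y-x')}{\varrho(x-x')}
\]
equals $1$ at $x$, is bounded by $2e^{-\Sigma}$ on the rest of $X$, and is bounded by $e^\Sigma$ everywhere. Its degree is at most $D+\Sigma\leq Cr^{d-1}\log(1/r)\,\ell$. Take $\phi=\sum_{x\in Y}\phi_x$. Since $d\geq2$ or $s<1$, \eqref{norm} gives $\|\phi\|_*\leq e^{\eps\ell}$ when $r$ is small and $\ell$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth} for $s<d$]
Let $\gamma_*=\gamma(\alpha_*,E_*)$. If $\gamma_*=0$, use \eqref{trivial}. So assume $0<\eps<\gamma_*/2$. We choose large integers $M$, $n_0$ and $L$, in this order, and put
\[
N_0=\Big(\min_{0<|k|\leq L}\|k\cdot\alpha_*\|\Big)^{-1},
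\]
which tends to infinity with $L$. The constants $C$ below do not depend on $M,n_0,L$. We take $U$ so small that $\|k\cdot\alpha\|/\|k\cdot\alpha_*\|\in[\frac12,2]$ for $0<|k|\leq L$. We also require that Lemma \ref{interp} applies on $U$ for $\ell\geq n_0$, with $B=2\nu+7$ and with $1/(8M^2)$ in place of $\eps$.

By unique ergodicity and the Thouless formula, $u_I(n_0)/|I|$ at $(\alpha_*,E_*)$ converges uniformly in $\theta$ to $\gamma(\alpha_*,E_*+ie^{-n_0})\geq\gamma_*$. Fix one length, much larger than $n_0/\eps$, at which this quotient exceeds $\gamma_*-\eps/8$. By continuity at that length and \eqref{bond}, we can arrange that
\begin{equation}\label{base}
u_I(n_0)\geq(\gamma_*-\eps/2)N\qquad\text{for all }(\alpha,E)\in U,\ \theta\in\T^d,\ N\geq N_0 .
\end{equation}

Fix $(\alpha,E)\in U$. We prove, by induction on admissible $N\geq N_0$, that
\begin{equation}\label{induct}
u_I(\lfloor N/M\rfloor)\geq(\gamma_*-\eps)N\qquad\text{for all }\theta\text{ and all }|I|=N .
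\end{equation}
This gives the proposition with $\eta=1/(2M)$. By \eqref{loss} and \eqref{base}, it suffices to show that the sum of $\cN_I(n)/N$ over $n_0\leq n\leq N/M$ is at most $\eps/2$. Every such $n$ falls into one of four cases.

\emph{Case 1: $n\leq N_0/M$.} Let $k$ minimise $\|k\cdot\alpha_*\|$ over $0<|k|\leq\min(L,L_n)$. By the choice of $U$ and Dirichlet's theorem,
\[
\frac1{2N}\leq\|k\cdot\alpha\|\leq\frac2{N_0}+Cn^{-d/s}.
\]
By Lemma \ref{slow}, and since $d/s>1$, these $n$ contribute at most $C(n_0^{-c}+M^{-c_0})$ for some $c>0$.

\emph{Case 2: $n\geq N/M^2$.} Take $\ell=t=\lceil\sqrt{nN}\rceil$ and $F=\lfloor N/\ell\rfloor$. This triple is separating, by Lemma \ref{interp} applied to $X=\{\alpha,\dots,N\alpha\}$. Lemma \ref{count} gives $\cN_I(n)\leq C\sqrt{N/n}$. These $n$ contribute at most $CM^{-1/2}$.

In the other two cases $N_0/M<n<N/M^2$, so that $N_0<Mn<5Mn<N$.

\emph{Case 3: one of $Mn$, $5Mn$ is not admissible.} Since $N$ is admissible, there is $q<5Mn$ with
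\begin{equation}\label{case3}
\frac{q^{-\nu}}{2N}\leq h:=\|q\alpha\|<\frac{q^{-\nu}}{2Mn}<\frac{q^{-\nu}}{2N_0}.
\end{equation}
On $U$ we have $\|k\cdot\alpha\|\geq1/(2N_0)$ for $0<|k|\leq L$. Taking $k=(q,0,\dots,0)$ shows that $q>L$. The lattice $\Gamma=\{k\in\Z^d:k\cdot\alpha_q\in\Z\}$ has index at most $q$, and $\|k\cdot\alpha\|\leq d|k|h/q$ on $\Gamma$. So every nonzero $k\in\Gamma$ has $|k|>L$. By Minkowski's second theorem \cite{Ca59}, the product of the successive minima of $\Gamma$ is at most $q$. Hence $\Gamma$ contains $d$ independent vectors of norm at most $q/L^{d-1}\leq L_n$. The last inequality holds because $L$ is large if $d\geq2$, and because $n_0$ is large and $s<1$ if $d=1$.

By Cramer's rule, one of these vectors satisfies $h/(d!\,q^d)\leq\|k\cdot\alpha\|\leq dh$. In view of \eqref{case3}, Lemma \ref{slow} applies to it, and
\[
\frac{\cN_I(n)}N\leq\frac Cn\Big(n^{-c_0}+(n/N)^{c_0}+(n\|q\alpha\|)^{c_0}\Big).
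\]
A given $q$ can occur only for $n\leq q^{-\nu}/\|q\alpha\|$. For that $q$, the last term sums to at most $Cq^{-\nu c_0}=Cq^{-2}$. Thus Case 3 contributes at most $C(n_0^{-c_0}+M^{-c_0}+1/L)$.

\emph{Case 4: both $Mn$ and $\ell=5Mn$ are admissible.} By the induction hypothesis, $u_J(n)\geq\gamma_*Mn/2\geq4n$ for all $J$ of length $\ell/5$. Let $F=\min(\lfloor\sqrt n\rfloor,\lfloor N/\ell\rfloor)$, so that $F\ell\leq\min(N,n^2)$. We look for $t\leq N/F$ such that
\begin{equation}\label{apart}
\|(jt+x)\alpha\|\geq n^{-B}\qquad(1\leq j<F,\ |x|<\ell).
\end{equation}
If $t=\ell$ fails, there is $q<F\ell$ with $q^{-\nu}/(2N)\leq h:=\|q\alpha\|<n^{-B}$. In that case take $t=q\lceil n^{3-B}/h\rceil$. Then $t\geq n^3\geq2\ell$ and $Ft\leq4Fq^{\nu+1}n^{3-B}N\leq N$. The point $(jt+x)\alpha_q$ is either zero or of norm at least $1/q$, while
\[
\tfrac12n^{3-B}\leq\|(jt+x)(\alpha-\alpha_q)\|\leq2n^{4-B}\leq\frac1{2q}.
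\]
This gives \eqref{apart}. By Lemma \ref{interp} the triple $(\ell,t,F)$ is separating. The second assertion of Lemma \ref{count} gives $\cN_I(n)\leq C(Nn^{-3/2}+M)$. Since $n<N/M^2$, Case 4 contributes at most $C(n_0^{-1/2}+1/M)$.

The four contributions add up to less than $\eps/2$ when $M,n_0,L$ are large. Case 4 does not occur for the smallest admissible $N\geq N_0$, so the argument also starts the induction.
\end{proof}

\section{Proof of Proposition \ref{periodic}}\label{sec4}

We use the estimates of Wegner and Minami in the following form \cite{Mi96,CGK09}. Let $B$ be a fixed real symmetric $q\times q$ matrix, and add to its diagonal independent centred Gaussians of variance $\varsigma^2$. For $j=1,2$, the probability that the resulting matrix has at least $j$ eigenvalues in a given interval of length $\delta$ is at most $(Cq\delta/\varsigma)^j$. Covering the $q\varsigma$-neighbourhood of $\sigma(B)$ by overlapping intervals of length $2\delta$, we deduce that for $\delta\leq\varsigma$
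\begin{equation}\label{minami}
\mathbb P(\text{two eigenvalues are within $\delta$ of each other})\leq Cq^4\delta/\varsigma+2qe^{-q^2/2}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{periodic} for $s<d$]
Fix $\eps$, let $M=\lceil6d/\eps^2\rceil$, and let $c>0$ be small. For a point $\alpha'\in\T^d$ of order $q$, put $O=\Z\alpha'\subset\T^d$ and $\Gamma=\{k\in\Z^d:k\cdot\alpha'\in\Z\}$. Let $\mathcal R_q$ be the set of those $\alpha'$ for which $\Gamma$ contains $d$ independent vectors of norm at most $L=\min(q,cq^{1/s})$. It has at most $q^d$ elements.

For irrational $\alpha$, the length of the shortest nonzero vector in the lattice of $\alpha_q$ tends to infinity. By Minkowski's second theorem and $s<d$, we have $\alpha_q\in\mathcal R_q$ for all large denominators $q$. It therefore suffices to prove (a) and (b) simultaneously for all $\alpha'\in\mathcal R_q$ in place of $\alpha_q$.

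\emph{Interpolation on cosets.} Each class of $\Z^d/\Gamma$ has a representative of norm at most $dL$. The average $P$ of the $q$ corresponding characters satisfies $|P|\leq1$, $P(0)=1$, and $P=0$ on $O\setminus\{0\}$. The lattice $\Gamma$ also has a basis of vectors of norm at most $dL$ \cite{Ca59}, and $O$ is the annihilator of $\Gamma$. By Cramer's rule, for every $y\in\T^d$ one of the basis vectors $k$ satisfies $\|k\cdot y\|\geq q^{-C}\dist(y,O)$.

Let $X_j=y_j+O$ be at most $2M$ distinct cosets, and let $x\in X_i$. With suitable basis vectors $k_j$, the polynomial
\[
\phi_x(y)=\Re\Big(P(y-x)\prod_{j\neq i}\frac{1-e^{2\pi ik_j\cdot(y-y_j)}}{1-e^{2\pi ik_j\cdot(x-y_j)}}\Big)
\]
equals $1$ at $x$ and vanishes on the rest of $\bigcup X_j$. If $c$ is small and $q$ is large, \eqref{norm} gives
\begin{equation}\label{coset}
\|\phi_x\|_*\leq e^{\eps q/5}\prod_{j\neq i}\dist(X_i,X_j)^{-1}.
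\end{equation}

\emph{Property (a).} Apply \eqref{split} and \eqref{coset} to the single coset $\theta+O$. Conditionally on $\xi'$, the matrix $A_q(\theta)$ has the form considered in \eqref{minami}, with $\varsigma=e^{-\eps q/4}$. So (a) fails with probability at most $e^{-\eps q/2}$. We apply Fubini's theorem, Markov's inequality and the Borel--Cantelli lemma. Almost surely, for all large $q$ and all $\alpha'\in\mathcal R_q$, (a) fails on a set of phases of measure at most $q^{-3}$.

\emph{Property (b).} Choose an $e^{-2q/\eps}$-net in the permitted range of $w$, with at most $Ce^{2dq/\eps}$ points. For $w$ in the net let
\[
\Theta_w=\big\{\theta:\dist\big(\sigma(A_q(\theta)),\sigma(A_q(\theta+w))\big)\leq2e^{-\eps q}\|w\|\big\}.
\]
As $f$ is Lipschitz, it is enough to show that $|\Theta_w|\leq q^{-3}$ for all these $w$.

Call $(\theta_1,\dots,\theta_M)$ \emph{spread} if the cosets $\theta_i+O$ are at mutual distance at least $q^{-5}$. Apply \eqref{split} and \eqref{coset} to the $2M$ cosets $\theta_i+O$ and $\theta_i+w+O$. Each of them is at distance $\|w\|$ from one other, and at distance at least $q^{-5}/2$ from the rest. So, conditionally on $\xi'$, the $2M$ matrices have independent Gaussian diagonals with $\varsigma=e^{-\eps q/4}\|w\|$. Wegner's estimate gives
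\[
\mathbb P(\theta_1,\dots,\theta_M\in\Theta_w)\leq(Cq^2e^{-3\eps q/4})^M .
\]
The $q^{-5}$-neighbourhood of a coset has measure at most $2q^{-4}$. Hence, if $|\Theta_w|>q^{-3}$, the spread tuples in $\Theta_w^M$ have measure at least $(q^{-3}/2)^M$. By Fubini's theorem and Markov's inequality,
\[
\mathbb P(|\Theta_w|>q^{-3})\leq(Cq^5e^{-3\eps q/4})^M\leq e^{-3dq/\eps}.
\]
This is summable over $w$, $\alpha'$ and $q$.
\end{proof}

\section{Proof of the propositions for analytic functions on the circle}\label{sec5}

Let $d=s=1$, so that $f$ is almost surely analytic. Interpolation on a whole period now has an exponential cost. We compensate by using analyticity, which allows us to interpolate only where the eigenvectors are concentrated. We rely on the theorem of Bourgain and Jitomirskaya \cite{BoJi02}: for analytic $f$ on $\T$, the function $\gamma$ on $\T\times\R$ is continuous at every point with irrational first coordinate.

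For $z$ in a bounded set, any $\alpha,\theta$, any denominator $q$ of $\alpha$ and any $N\geq1$, we have
\begin{equation}\label{koksma}
\frac1q\sum_{x=1}^q\frac1N\log\|\Phi_{x+[1,N]}(z)\|\geq\gamma(\alpha,z)-C\Big(\frac Nq+\frac1N\Big).
\end{equation}
Indeed, the squared Hilbert--Schmidt norm of $\Phi_{[1,N]}$ is at least $2$ for real $\theta$, and it extends to a fixed strip with the bound $e^{CN}$. It is therefore within a factor $2$ of a positive trigonometric polynomial $P$ of degree $CN$. The function $(2N)^{-1}\log P$ is bounded by $C$ and has at most $CN$ intervals of monotonicity, so its variation is at most $CN$. By the Denjoy--Koksma inequality, its Birkhoff sum of length $q$ differs from $q$ times its integral by at most this variation. Subadditivity now gives \eqref{koksma}.

\begin{proof}[Proof of Proposition \ref{growth} for $d=s=1$]
Let $z=E+ie^{-\eta q}$ and $N=\lfloor\sqrt\eta\,q\rfloor$. Up to sign, the entries of $\Phi_\Lambda(z)$ are the determinants of $H_\Lambda-z$ with none, one or both of the end sites deleted. Each deletion multiplies the determinant by a diagonal entry of a resolvent. Hence $u_\Lambda(z)\geq\log\|\Phi_\Lambda(z)\|-2\eta q-1$.

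Cut $J$ into intervals of length $N$ and at most two shorter ones, and average over the $N$ positions of the cuts. By \eqref{trivial}, \eqref{bond} and \eqref{koksma}, $u_J(z)\geq(\gamma(\alpha,z)-C\sqrt\eta)q$ for large $q$. The Thouless formula gives $\gamma(\alpha,z)\geq\gamma(\alpha,E)$. It remains to take $\eta$ small and to use the continuity of $\gamma$ at $(\alpha_*,E_*)$.
\end{proof}

Given $L\in\N$, we divide $\Z/q\Z$ into the $L$ \emph{arcs} $(jq/L,(j+1)q/L]$.

\begin{lemma}\label{arcs}
Let $\alpha$ be irrational with $\gamma_0>0$, and let $\kappa>0$. There are $L\in\N$ and $c>0$ such that the following holds for all large denominators $q$.
\begin{enumerate}[(i)]
\item For every $\theta$, each unit eigenvector of $A_q(\theta)$ has norm at most $e^{-cq}$ outside some union $Y$ of arcs with $|Y|\leq\kappa q$.
\item For every union $Y$ of arcs there are real trigonometric polynomials $\phi_x$ $(x\in Y)$ and $\phi$, of degree at most $2|Y|$ and $C^1$ norm $e^{o(q)}$, such that
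\[
\phi_x(y\alpha_q)=\delta_{xy},\qquad\phi(y\alpha_q)=0,\qquad\phi'(y\alpha_q)=1\qquad(y\in Y).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $E$ be the eigenvalue, $\gamma=\gamma(\alpha,E)\geq\gamma_0$, and $N=20\lceil q/L\rceil$. Let $\eps'>0$ be small. By \eqref{furman}, continuity and compactness, at the frequency $\alpha_q$ we have $\|\Phi_J(E)\|\leq Ce^{(\gamma+\eps')|J|}$ and $\gamma(\alpha_q,E)\geq\gamma-\eps'$, uniformly in $E\in\cE$. Call $x$ bad if $\|\Phi_{(x-N/2,x+N/2]}(E)\|<e^{0.9\gamma N}$. By \eqref{koksma} and Markov's inequality, at most $C(\eps'+1/L)q/\gamma_0\leq\kappa q$ sites of a period are bad, for suitable $\eps'$ and $L$.

Let $Y$ be the union of the arcs which consist only of bad sites. Any $y\notin Y$ is within $N/20$ of a site $x$ that is not bad. For one of the four intervals $\Lambda$ corresponding to the entries of the transfer matrix around $x$, we have $|\det(H_\Lambda-E)|\geq\frac12e^{0.9\gamma N}$. By Cramer's rule, the entries of $G_\Lambda$ from $y$ to the ends of $\Lambda$ are at most $Ce^{0.6(\gamma+\eps')N-0.9\gamma N}\leq e^{-\gamma_0N/5}$. The periodic extension $\psi$ of the eigenvector solves the equation and is bounded by $1$. Hence $|\psi(y)|\leq2e^{-\gamma_0N/5}$.

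(ii) Let $v_x=e^{2\pi ix\alpha_q}$ and $Q_Y(v)=\prod_{x\in Y}(v-v_x)$. As $\alpha_q\to\alpha$, the points $v_x$ of each arc become equidistributed on the unit circle. Truncating the logarithm from below, we get $\max_{|v|=1}|Q_Y(v)|\leq e^{o(q)}$, and likewise for the complement $Y^c$. Since $Q_YQ_{Y^c}=v^q-1$,
\[
|Q_Y'(v_x)|=q/|Q_{Y^c}(v_x)|\geq e^{-o(q)}\qquad(x\in Y).
\]
By Bernstein's inequality, the Lagrange polynomials $P_x(v)=Q_Y(v)/((v-v_x)Q_Y'(v_x))$ and their derivatives are at most $e^{o(q)}$ on the circle. With $v=e^{2\pi i\theta}$, take
\[
\phi_x(\theta)=\Re P_x(v),\qquad\phi(\theta)=\Re\sum_{x\in Y}\frac{P_x(v)Q_Y(v)}{2\pi i\,v_xQ_Y'(v_x)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{periodic} for $d=s=1$]
Fix $L\in\N$ and rationals $\eps$ and $0<c<\eps/2$. Put $\kappa=\eps/(20\rho)$ and $\delta=e^{-\eps q}$. Let $\alpha'\in\T$ have order $q$, and let $Y$ be a union of arcs with $|Y|\leq2\kappa q$. Call $(\alpha',Y)$ \emph{tame} if polynomials as in Lemma \ref{arcs}(ii) exist at the frequency $\alpha'$ with $C^1$ norm at most $e^{cq/10}$. By \eqref{norm}, they then satisfy $\|\cdot\|_*\leq\lambda^{-1}e^{\eps q/4}$. Tameness does not depend on $f$, and there are at most $2^Lq$ tame pairs.

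Fix a tame pair and a phase $\theta$, and form $A_q(\theta)$ with the frequency $\alpha'$. Call a unit vector \emph{concentrated} if its norm outside $Y$ is at most $e^{-cq}$. We show that two events have exponentially small probability.

\emph{First event: $A_q(\theta)$ has two orthonormal concentrated eigenvectors whose eigenvalues are within $\delta$.} Let $\varsigma=\delta e^{cq/2}$. By \eqref{split}, write $\xi=\xi'+\varsigma\sum_{x\in Y}\zeta_x\phi_x(\cdot-\theta)$. Let $B$ be the matrix formed with $f_0+\xi'$. Introduce further independent standard Gaussians $\zeta_x$, $x\notin Y$, and put $\tilde A=B+\varsigma\operatorname{diag}(\zeta_x)$.

The diagonal matrix $A_q(\theta)-\tilde A$ vanishes on $Y$. If all $|\zeta_x|\leq q$, its norm is at most $2\varsigma q^2e^{cq/10}$, so it maps concentrated vectors to vectors of norm at most $\delta$. On the first event, $\tilde A$ then has two eigenvalues within $C\delta$ of each other. By \eqref{minami}, the probability is at most $Cq^4e^{-cq/2}$.

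\emph{Second event: $\|f'\|_\infty\leq q$, the eigenvalues of $A_q(\theta)$ are at least $e^{-cq/10}$ apart, and for some $j$ the $j$-th eigenvector is concentrated and its eigenvalue satisfies $|E_j'(\theta)|\leq2\delta$.} Fix $j$. Write $\xi=\xi'+\zeta\phi(\cdot-\theta)$, where $\zeta$ has variance $\delta$, and condition on $\xi'$. Suppose the event occurs for two values $\zeta_1,\zeta_2\in[-q\sqrt\delta,q\sqrt\delta]$, with real unit eigenvectors $\psi_1,\psi_2$.

The two matrices differ in norm by much less than the spacing $e^{-cq/10}$. Their difference vanishes on $Y$, so it maps $\psi_1$ to a vector of norm at most $|\zeta_1-\zeta_2|e^{-0.9cq}$. Hence, with a suitable choice of sign, $\|\psi_1-\psi_2\|\leq C|\zeta_1-\zeta_2|e^{-0.8cq}$. Now
\[
E_j'(\theta)=\sum_xf'(\theta+x\alpha')\psi(x)^2,
\]
and $\phi'(y\alpha')=1$ for $y\in Y$. So the two values of $E_j'(\theta)$ differ by $(1+o(1))(\zeta_1-\zeta_2)$, and $|\zeta_1-\zeta_2|\leq5\delta$. Summing over $j$, the second event has probability at most $Cq\sqrt\delta$.

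As in Section \ref{sec4}, the following now holds almost surely, for all $L,\eps,c$ and all large $q$. For each of the two events, the set of phases at which it occurs for some tame pair has measure at most $q^{-3}$.

Let $\alpha$ and $\eps$ be given. Take $L$ and a rational $c<\eps/2$ from Lemma \ref{arcs}. For large $q$, all pairs $(\alpha_q,Y)$ with $|Y|\leq2\kappa q$ are tame, and any two eigenvectors are concentrated on one such $Y$. The bound for the first event proves (a), for every $\eps$, outside a set of measure $q^{-3}$. Use this with $c/10$ in place of $\eps$, together with the bound for the second event. Outside a set of measure $2q^{-3}$, the eigenvalues are then at least $\delta$ apart and $|E_j'(\theta)|>2\delta$ for all $j$.

On $[\theta-\delta^3,\theta+\delta^3]$ each eigenvalue moves by at most $C\delta^3$. Second order perturbation theory gives $|E_j''|\leq C/\delta$ there, and so $|E_j'|\geq\delta$. For $\|w\|\leq\delta^3$ it follows that $|E_j(\theta+w)-E_j(\theta)|\geq\delta\|w\|$, while $|E_j(\theta+w)-E_{j'}(\theta)|\geq\delta/2$ for $j\neq j'$. This is (b).
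\end{proof}

\begin{thebibliography}{BJLWWY25}

\bibitem[AYZ17]{AYZ17} Avila, A., You, J. and Zhou, Q., 2017. \emph{Sharp phase transitions for the almost Mathieu operator.} Duke Math. J. 166.

\bibitem[Bo05]{Bo05} Bourgain, J., 2005. \emph{Positivity and continuity of the Lyapounov exponent for shifts on $\T^d$ with arbitrary frequency vector and real analytic potential.} J. Anal. Math. 96.

\bibitem[BoJi02]{BoJi02} Bourgain, J. and Jitomirskaya, S., 2002. \emph{Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential.} J. Stat. Phys. 108.

\bibitem[BJLWWY25]{BJLWWY25} Bradshaw, M., de Jong, T., Liu, W., Wang, A., Wang, X. and Yang, B., 2025. \emph{Quantum dynamical bounds for quasi-periodic operators with Liouville frequencies.} arXiv:2510.25603.

\bibitem[Ca59]{Ca59} Cassels, J.W.S., 1959. \emph{An introduction to the geometry of numbers.} Springer.

\bibitem[Ch08]{Ch08} Chan, J., 2008. \emph{Method of variations of potential of quasi-periodic Schr\"odinger equations.} Geom. Funct. Anal. 17.

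\bibitem[Ch12]{Ch12} Chulaevsky, V., 2012. \emph{Anderson localization for generic deterministic operators.} J. Funct. Anal. 262.

\bibitem[ChSo19]{ChSo19} Chulaevsky, V. and Sodin, S., 2019. \emph{Anderson localisation in stationary ensembles of quasiperiodic operators.} arXiv:1906.05752.

\bibitem[CGK09]{CGK09} Combes, J.-M., Germinet, F. and Klein, A., 2009. \emph{Generalized eigenvalue-counting estimates for the Anderson model.} J. Stat. Phys. 135.

\bibitem[DKS10]{DKS10} Damanik, D., Killip, R. and Simon, B., 2010. \emph{Perturbations of orthogonal polynomials with periodic recursion coefficients.} Ann. of Math. 171.

\bibitem[DaTc07]{DaTc07} Damanik, D. and Tcheremchantsev, S., 2007. \emph{Upper bounds in quantum dynamics.} J. Amer. Math. Soc. 20.

\bibitem[DaTc08]{DaTc08} Damanik, D. and Tcheremchantsev, S., 2008. \emph{Quantum dynamics via complex analysis methods: general upper bounds without time-averaging and tight lower bounds for the strongly coupled Fibonacci Hamiltonian.} J. Funct. Anal. 255.

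\bibitem[Fu97]{Fu97} Furman, A., 1997. \emph{On the multiplicative ergodic theorem for uniquely ergodic systems.} Ann. Inst. H. Poincar\'e Probab. Statist. 33.

\bibitem[Go76]{Go76} Gordon, A.Y., 1976. \emph{The point spectrum of the one-dimensional Schr\"odinger operator.} Uspekhi Mat. Nauk 31.

\bibitem[Ha24]{Ha24} Haeming, L., 2024. \emph{Quasiballistic transport for discrete one-dimensional quasiperiodic Schr\"odinger operators.} arXiv:2407.14228.

\bibitem[HaJi19]{HaJi19} Han, R. and Jitomirskaya, S., 2019. \emph{Quantum dynamical bounds for ergodic potentials with underlying dynamics of zero topological entropy.} Anal. PDE 12.

\bibitem[HSY92]{HSY92} Hunt, B., Sauer, T. and Yorke, J., 1992. \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces.} Bull. Amer. Math. Soc. 27.

\bibitem[JLT25]{JLT25} Jitomirskaya, S., Liu, W. and Tcheremchantsev, S., 2025. \emph{Lower bounds on concentration through Borel transforms and quantitative singularity of spectral measures near the arithmetic transition.} arXiv:2501.12153.

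\bibitem[JiMa17]{JiMa17} Jitomirskaya, S. and Mavi, R., 2017. \emph{Dynamical bounds for quasiperiodic Schr\"odinger operators with rough potentials.} Int. Math. Res. Not. 2017.

\bibitem[JiZh22]{JiZh22} Jitomirskaya, S. and Zhang, S., 2022. \emph{Quantitative continuity of singular continuous spectral measures and arithmetic criteria for quasiperiodic Schr\"odinger operators.} J. Eur. Math. Soc. 24.

\bibitem[La96]{La96} Last, Y., 1996. \emph{Quantum dynamics and decompositions of singular continuous spectra.} J. Funct. Anal. 142.

\bibitem[LiWa26]{LiWa26} Liu, W. and Wang, X., 2026. \emph{Sharp logarithmic quantum dynamics for quasiperiodic Schr\"odinger operators.} arXiv:2608.29339.

\bibitem[Mi96]{Mi96} Minami, N., 1996. \emph{Local fluctuation of the spectrum of a multidimensional Anderson tight binding model.} Comm. Math. Phys. 177.

\bibitem[ShSo23]{ShSo23} Shamis, M. and Sodin, S., 2023. \emph{Upper bounds on quantum dynamics in arbitrary dimension.} J. Funct. Anal. 285.

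\bibitem[WaYo13]{WaYo13} Wang, Y. and You, J., 2013. \emph{Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles.} Duke Math. J. 162.

\bibitem[XuZh26]{XuZh26} Xu, J. and Zhang, S., 2026. \emph{Energy discontinuity of the Lyapunov exponent for quasiperiodic Schr\"odinger operators with Gevrey potentials.} arXiv:2610.32623.

\end{thebibliography}
\end{document}
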